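\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Rl}{\mathbb{R}}
\newcommand{\Cl}{\mathbb{C}}
\newcommand{\Hil}{\mathcal{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}

\title{Energy nuclearity and\\ the area law for the vacuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an area law for the vacuum of a local quantum field theory in $d\geq2$ space dimensions whose Buchholz--Wichmann nuclearity index obeys the Stefan--Boltzmann bound $\exp(c(r/\beta)^d)$. The theory need not be free or massive. The mutual information between a ball of radius $r\leq R$ and the exterior of the concentric ball of radius $r+s$ is $O((R/s)^{d-1})$, for all $r$ outside a set of arbitrarily small relative measure. The bound holds without exceptions in dilation covariant theories, and also for regions separated by a Lipschitz graph. The main tool is an inequality between energy and relative entropy, which comes from a weighted composition of the modular flow on its strip of analyticity.
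\end{abstract}

\section{Introduction}

The entanglement of the vacuum between a region of space and its complement is expected to grow like the area of their common boundary. This {\em area law} goes back to computations for free fields \cite{BKLS,Sre}. Local algebras have no density matrices, so in the continuum one separates the two regions by a collar and measures their correlations by the mutual information \cite{CHMY,HS}. Let $I(r,r+s)$ denote the vacuum mutual information between the algebra $\A(B_r)$ of a ball in $\Rl^d$ and the commutant $\A(B_{r+s})'$. For $d\geq2$, the expected bound is
\begin{equation}\label{area}
I(r,r+s)\leq C\,(r/s)^{d-1},\qquad 0<s\leq r.
\end{equation}
It implies the same bound for smaller measures of entanglement, such as the relative entropy of entanglement and the distillable entanglement.

Since mutual information is additive under tensor products of theories, \eqref{area} requires a restriction on the number of degrees of freedom. The standard one is the nuclearity condition of Buchholz and Wichmann \cite{BW}. It concerns the maps $\Theta_{\beta,r}:A\mapsto e^{-\beta H}A\Om$ on $\A(B_r)$, where $H$ is the Hamiltonian and $\Om$ the vacuum. Their nuclear norms play the role of partition functions, and the Stefan--Boltzmann law reads
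\begin{equation}\label{SB}
\log\|\Theta_{\beta,r}\|_1\leq c\,(r/\beta)^d,\qquad 0<\beta\leq r.
\end{equation}
In this paper, we show how to pass from the volume in \eqref{SB} to the area in \eqref{area}, in a general theory.

\bigskip

Three lines of earlier work lead to this question. The first is operator-algebraic. Nuclearity implies the split property \cite{BW,BDF}, and Narnhofer used it to estimate entropies \cite{Nar}. Hollands and Sanders \cite{HS} derived from it upper bounds on the relative entropy of entanglement. For thin collars, these are at best of the order of $\log\|\Theta_{s,r}\|_1$, that is, of a volume. They also proved lower bounds of area type, while their upper bounds close to an area law concern free fields. Panebianco and Wegener \cite{PW} showed that the mutual information is finite under modular $p$-nuclearity with $p<1$. We know of no earlier model-independent upper bound of area type for $d\geq2$.

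The second line concerns lattice systems. For finite-dimensional sites and bounded interactions, a spectral gap implies an area law in one dimension \cite{Has}, and a recent preprint treats two dimensions \cite{OAI}. Closer to our hypothesis are the results of Masanes \cite{Mas} and of Brand\~ao and Cramer \cite{BC}, who assume bounds on the density of states or on the specific heat. For a specific heat of order $T^d$, which corresponds to \eqref{SB}, the entropy bound of \cite{BC} is $r^{d-1+1/(d+1)}$. For an exponentially small specific heat, it is $r^{d-1}\log r$.

Thirdly, Swingle and McGreevy \cite{SM} argued that thermodynamics alone should enforce the area law. Their argument assumes that the reduced vacuum behaves like a locally thermal state, with temperature inversely proportional to the distance from the boundary. Our estimates have the form predicted by this picture, and make no such assumption.

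\bigskip

Our analytic tool is suggested by the work of Lechner, Li, Queff\'elec and Rodr\'iguez-Piazza \cite[Sect.~3]{LLQR}. They regard the domain of $\Delta^{1/2}$, for a modular operator $\Delta$, as a Hardy space on a strip. Positivity of the energy turns translations into bounded analytic weights, and a Riemann map then produces weighted composition operators. Their setting is a wedge, where the modular group is geometric. We apply the same construction to the relative modular operator of an arbitrary algebra, with an operator-valued weight built from a locally perturbed Hamiltonian.

This is done in Section~\ref{S:modular}. The result is that a state of relative entropy $S$ with respect to the vacuum can be reproduced, at distance $l$ from the boundary of its region, with energy at most $S/(\pi l)$.

In Section~\ref{S:general}, we deduce a volume bound for the mutual information which does not depend on the shape of the regions. We then apply it to two interlaced families of shells. It turns out that the {\em sum} of the mutual informations across any number of disjoint nested collars obeys the same volume bound as a single one (Theorem~\ref{main}).

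Section~\ref{S:nets} contains the area law for local nets (Theorem~\ref{nets}). We obtain it for all pairs of regions separated by a Lipschitz graph, and for balls of most radii. It holds for every radius if the theory is dilation covariant, or if the nuclearity bound is also extensive for spherical shells. We do not decide whether exceptional radii can occur otherwise.

\section{Modular theory and weighted composition on strips}\label{S:modular}

\subsection{Preliminaries}

Throughout, $\Hil$ is a separable Hilbert space, $H\geq0$ is self-adjoint, and $\Om$ is a unit vector with $H\Om=0$. We write $\omega=\langle\Om,\cdot\,\Om\rangle$ and $\alpha_t(A)=e^{itH}Ae^{-itH}$. Density matrices are identified with normal states on $\B(\Hil)$, and $S(\rho)$ is the von Neumann entropy.

Let $\varphi$ be a normal state on a von Neumann algebra $\Q\subset\B(\Hil)$, and let $P\in\Q$ be the support of $\omega|_\Q$. The relative modular operator $\Delta$ is the positive operator associated with the closure of the form
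\begin{equation}\label{form}
\|\Delta^{1/2}A\Om\|^2=\varphi(APA^*),\qquad A\in\Q,
\end{equation}
extended by zero on $(\Q\Om)^\perp$. Its complex powers are taken on its support. If $\varphi(P)<1$, Araki's relative entropy is infinite. Otherwise it is
\begin{equation}\label{araki}
S_\Q(\varphi\|\omega)=\int\lambda\log\lambda\;d\mu(\lambda),
\end{equation}
where $\mu$ is the spectral measure of $\Delta$ in $\Om$. Relative entropy decreases under normal unital completely positive maps, is jointly lower semicontinuous, and converges along increasing sequences of subalgebras with weakly dense union \cite{Ara,OP}.

An inclusion of von Neumann algebras is {\em split} if there is a type~I factor between them. If $\X\subset\Y'$ is split, then $A\otimes B\mapsto\omega(AB)$ defines a normal state $\hat\omega$ on $\X\bar\otimes\Y$, and the mutual information is
$$I(\X:\Y)=S_{\X\bar\otimes\Y}(\hat\omega\|\omega\otimes\omega).$$
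It increases with $\X$ and $\Y$. We recall that a density matrix $\rho$ on a tensor product, with marginals $\rho_1,\rho_2$, satisfies
\begin{equation}\label{AL}
S(\rho\|\rho_1\otimes\rho_2)\leq2\min\{S(\rho_1),S(\rho_2)\}.
\end{equation}
We also need the following form of Bures' inequality \cite{Bur}.

\begin{lemma}\label{bures}
Suppose that the vector functionals $\omega_\xi,\omega_\eta$ on a von Neumann algebra $\N$ satisfy $\|\omega_\xi-\omega_\eta\|\leq\eps$. Then $\|\xi-V\eta\|^2\leq\eps$ for some contraction $V\in\N'$.
\end{lemma}
\begin{proof}
The functional $\psi=\omega_\eta+(\omega_\xi-\omega_\eta)_+$ dominates $\omega_\xi$ and $\omega_\eta$. Sakai's Radon--Nikodym theorem \cite[Thm.~1.24.3]{Sak} gives $h\in\N$ with $0\leq h\leq1$ and $\omega_\eta=\psi(h\cdot h)$. Thus $\|Ah\xi\|\leq\|A\eta\|$ for all $A\in\N$, so that $h\xi=V\eta$ with a contraction $V\in\N'$. Finally, $\|\xi-h\xi\|^2\leq\psi((1-h)^2)\leq\psi(1-h^2)\leq\eps$.
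\end{proof}

\subsection{From relative entropy to energy}

The next theorem uses only positivity of the energy and a buffer between two algebras. The vector $\Om$ need not be cyclic or separating, and $\ker H$ may have any dimension.

\begin{theorem}\label{energy}
Let $l>0$, and let $\Q_0,\Q$ be von Neumann algebras with $\alpha_t(\Q_0)\subset\Q$ for $|t|\leq l$. Let $\varphi$ be a normal state on $\Q$ such that
$$E:=\frac{S_\Q(\varphi\|\omega)}{\pi l}<\infty.$$
\begin{enumerate}
\item[i)] If $Z=Z^*\in\Q_0$ and $Z\leq H$, then $\varphi(Z)\leq E$.
\item[ii)] There are density matrices $\rho_n$ on $\Hil$ with $\|(\rho_n-\varphi)|_{\Q_0}\|\to0$ and $\limsup_n\Tr(\rho_nH)\leq E$.
\end{enumerate}
\end{theorem}
\begin{proof}
{\em i)} On the upper half plane, consider the weight and the symbol
$$w(z)=e^{iz(H-Z)},\qquad \tau(z)=\frac12+\frac{i}{2\pi}\log\frac{l+z}{l-z}.$$
Since $H-Z\geq0$, the weight is analytic, contractive, and strongly continuous up to $\Rl$. The symbol is a Riemann map onto the strip $0<{\rm Re}\,\zeta<\frac12$. On the boundary, ${\rm Re}\,\tau(t)=0$ for $|t|>l$, whereas
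$$\tau(t)=\tfrac12+i\vartheta(t)\quad\text{for }|t|<l,\qquad \vartheta(t)=\frac{t}{\pi l}+O(t^3)\in\Rl.$$

The unitaries $u(t)=e^{it(H-Z)}e^{-itH}$ solve $u'(t)=-iu(t)\alpha_t(Z)$. By the Dyson series, $u(t)\in\Q$ for $|t|\leq l$. For these $t$, \eqref{form} shows that $w(t)\Om=u(t)\Om$ lies in the domain of $\Delta^{1/2}$, with $\|\Delta^{1/2}w(t)\Om\|\leq1$. As $\varphi(P)=1$, the vector $\eta=\Delta^{1/2}\Om$ has norm one. Hence
$$F(t):=\langle\eta,\Delta^{\tau(t)}w(t)\Om\rangle$$
is defined for all real $t\neq\pm l$, and $|F(t)|\leq1$.

We claim that $F$ is the boundary function of an element of $H^\infty$ of the half plane. Let $P_n$ be the spectral projection of $\Delta$ for $[1/n,n]$. The functions $F_n(z)=\langle\eta,\Delta^{\tau(z)}P_nw(z)\Om\rangle$ are bounded and analytic, so they are the Poisson integrals of their boundary values. These boundary values have modulus at most $1$ and converge pointwise to $F$. The Poisson integral of $F$, again denoted $F$, is therefore analytic and bounded by $1$.

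We now expand $F$ at $0$ along the real axis. For $|t|<l$,
$$F(t)=\int\lambda^{1+i\vartheta(t)}d\mu(\lambda)+\big\langle\Delta^{-i\vartheta(t)}\eta,\;\Delta^{1/2}(u(t)-1)\Om\big\rangle.$$
By \eqref{araki} and dominated convergence, the first term is $1+itE+o(t)$. The operators $(u(t)-1)/t$ are bounded by $\|Z\|$ and tend to $-iZ$ strongly, together with their adjoints. By \eqref{form}, the second term is thus $-it\varphi(ZP)+o(t)=-it\varphi(Z)+o(t)$. So
$$F(t)=1+i\gamma t+o(t),\qquad \gamma:=E-\varphi(Z).$$
In particular, the $H^\infty$ functions $(F(z)-1)/(z+i\delta)$, $\delta>0$, have uniformly bounded boundary values. It follows that $(F(z)-1)/z$ lies in $H^\infty$. Its boundary function has the limit $i\gamma$ at $0$, and hence so does its Poisson integral. This gives $F(iy)=1-\gamma y+o(y)$ as $y\searrow0$. Since $|F|\leq1$, we conclude that $\gamma\geq0$.

\smallskip
\noindent{\em ii)} Let $K$ be the set of all pairs $(\rho|_{\Q_0},e)$, where $\rho$ is a density matrix and $\Tr(\rho H)\leq e<\infty$. This is a convex subset of the direct sum of $\Rl$ and the hermitian part of the predual of $\Q_0$. If $(\varphi|_{\Q_0},E)$ were not in its closure, there would be $Z=Z^*\in\Q_0$ and $b,c\in\Rl$ such that
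$$\Tr(\rho Z)-be\leq c<\varphi(Z)-bE\qquad\text{on }K.$$
Letting $e\to\infty$ shows $b\geq0$. Both inequalities survive a small increase of $b$, so after rescaling we may take $b=1$. Then $Z-c\leq H$ and $\varphi(Z-c)>E$, in contradiction to {\em i)}.
\end{proof}

\noindent{\bf Remark.} For half-sided modular inclusions, Ceyhan and Faulkner \cite{CF} identified the least null energy compatible with a given state as a derivative of the relative entropy; see also the proof of Hollands and Longo \cite{HL}. Theorem~\ref{energy} is an inequality in the same spirit. We will need it for algebras which no non-zero translation maps into themselves.

\section{Mutual information and nuclearity}\label{S:general}

\subsection{Entropy of localized states}

For a von Neumann algebra $\R$ on $\Hil$, let $\nu_\beta(\R)$ be the nuclear norm of the map $\R\ni A\mapsto e^{-\beta H}A\Om$. That is, $\nu_\beta(\R)$ is the infimum of $\sum_j\|\chi_j\|\|\xi_j\|$ over all representations
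\begin{equation}\label{nuc}
e^{-\beta H}A\Om=\sum_j\chi_j(A)\,\xi_j,\qquad \chi_j\in\R^*,\quad\xi_j\in\Hil.
\end{equation}
The first part of the following lemma expresses the familiar interpretation of $\nu_\beta$ as a partition function \cite{BW,Nar}.

\begin{lemma}\label{local}
Suppose that $\nu_\beta(\R)<\infty$.
\begin{enumerate}
\item[i)] If a density matrix $\sigma$ agrees with $\omega$ on $\R'$, then
$$S(\sigma)\leq2\beta\Tr(\sigma H)+2\log\nu_\beta(\R).$$
\item[ii)] Let $\sigma_n$ be density matrices with $\|(\sigma_n-\omega)|_{\R'}\|\to0$ and $\limsup_n\Tr(\sigma_nH)<\infty$. If $Q_m\uparrow1$ are projections of finite rank, then
$$\lim_m\;\limsup_n\;\Tr(\sigma_n(1-Q_m))=0.$$
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\sigma$ have eigenvalues $p_i$ and orthonormal eigenvectors $\psi_i$, and put $\eps=\|(\sigma-\omega)|_{\R'}\|$. We apply Lemma~\ref{bures} to $\R'\otimes1$ on $\Hil\otimes\ell^2$, with $\xi=\sum_i\sqrt{p_i}\,\psi_i\otimes e_i$ and $\eta=\Om\otimes e_1$. The first column of $V$ consists of operators $v_i\in\R$ with
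$$\sum_iv_i^*v_i\leq1,\qquad \sum_i\|\sqrt{p_i}\,\psi_i-v_i\Om\|^2\leq\eps.$$
Since $\|\sum_ic_iv_i\|\leq\|c\|_{\ell^2}$, we have
\begin{equation}\label{col}
\sum_i|\chi(v_i)|^2\leq\|\chi\|^2,\qquad\chi\in\R^*.
\end{equation}

\noindent{\em i)} Here $\eps=0$. By \eqref{nuc}, \eqref{col} and the Cauchy--Schwarz inequality,
$$\sum_i\sqrt{p_i}\,\langle\psi_i,e^{-\beta H}\psi_i\rangle=\sum_{i,j}\chi_j(v_i)\langle\psi_i,\xi_j\rangle\leq\sum_j\|\chi_j\|\|\xi_j\|.$$
We may assume $\Tr(\sigma H)<\infty$. By Jensen's inequality, used twice, the left side is at least
$$\sum_{p_i>0}p_i\exp\big(-\tfrac12\log p_i-\beta\|H^{1/2}\psi_i\|^2\big)\geq\exp\big(\tfrac12S(\sigma)-\beta\Tr(\sigma H)\big).$$

\noindent{\em ii)} Let $\Pi$ be the spectral projection of $H$ for $[0,\Lambda]$. We write $\sqrt{p_i}\,\psi_i$ as the sum of $(1-\Pi)\sqrt{p_i}\,\psi_i$, $\Pi(\sqrt{p_i}\,\psi_i-v_i\Om)$ and $\Pi v_i\Om$. Then \eqref{nuc}, \eqref{col} and Minkowski's inequality give
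$$\big(\Tr\sigma(1-Q_m)\big)^{1/2}\leq\Big(\frac{\Tr(\sigma H)}{\Lambda}\Big)^{1/2}+\sqrt\eps+\sum_j\|\chi_j\|\,\|(1-Q_m)e^{\beta H}\Pi\xi_j\|.$$
We take $\sigma=\sigma_n$, and let $n$, then $m$, then $\Lambda$ tend to infinity.
\end{proof}

\subsection{A general upper bound}

Fix exponents $1<p\leq q$. We call a function $\Phi:(0,\infty)\to(0,\infty)$ {\em admissible} if
\begin{equation}\label{adm}
\lambda^p\,\Phi(\lambda\beta)\leq\Phi(\beta)\leq\lambda^q\,\Phi(\lambda\beta),\qquad\beta>0,\quad\lambda\geq1.
\end{equation}
The main example is a multiple of $\beta^{-d}$ with $d\geq2$. In this section, the constants implied by $\lesssim$ depend only on $p$ and $q$.

\begin{theorem}\label{volume}
Let $\X$ be a type~I factor, and let $\Y,\R$ be von Neumann algebras with $\alpha_t(\X)\subset\R\cap\Y'$ for $|t|\leq l$. If $\log\nu_\beta(\R)\leq\Phi(\beta)$ for $0<\beta\leq l$, with $\Phi$ admissible, then
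$$I(\X:\Y)\lesssim\Phi(l).$$
\end{theorem}
\begin{proof}
The factor $\X$ is generated by an increasing sequence of finite-dimensional subfactors. It is therefore enough to bound $I(\F:\Y)$ for a subfactor $\F\cong M_N(\Cl)$, uniformly in $N$. For $0<u\leq l$, we set
$$\Y_u=\bigcap_{|t|\leq u}\alpha_t(\X)',\qquad i(u)=I(\F:\Y_u).$$
Then $\Y_u$ contains $\Y$ and $\R'$, and $\alpha_t(\Y_u)\subset\Y_{u/2}$ for $|t|\leq u/2$. By \eqref{AL}, we have $i(u)\leq I(\F:\F')\leq2\log N$.

We apply Theorem~\ref{energy}~{\em ii)} on $\Hil\otimes\Hil$, with the Hamiltonian $1\otimes H$, the vector $\Om\otimes\Om$, and
$$\Q_0=\F\otimes\Y_u,\qquad\Q=\F\otimes\Y_{u/2},\qquad\varphi=\hat\omega,\qquad E=\frac{2\,i(u/2)}{\pi u}.$$
Restricting the resulting states to $\F\otimes\B(\Hil)$, we obtain density matrices $\rho_n$ on $\Cl^N\otimes\Hil$. Their second marginals satisfy the assumptions of Lemma~\ref{local}~{\em ii)}, because $\R'\subset\Y_u$. Pass to a subsequence which converges to some $\rho$ on the compact operators. By the lemma, $\Tr\rho=1$, so the convergence holds in trace norm. Hence $\rho$ agrees with $\hat\omega$ on $\F\otimes\Y_u$. Its second marginal $\sigma$ agrees with $\omega$ on $\R'$, and $\Tr(\sigma H)\leq E$ by lower semicontinuity. Monotonicity of the relative entropy, \eqref{AL} and Lemma~\ref{local}~{\em i)} now give
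$$i(u)\leq2S(\sigma)\leq\frac{8\beta}{\pi u}\,i(u/2)+4\Phi(\beta),\qquad0<\beta\leq l.$$
We choose $\beta=\eps u$ with $3\eps=2^{-q-1}$, so that $i(u)\leq3\eps\,i(u/2)+4\Phi(\eps u)$. As $i$ is bounded, this can be iterated indefinitely, and \eqref{adm} yields
\[
I(\F:\Y)\leq i(l)\leq4\sum_{j\geq0}(3\eps)^j\,\Phi(\eps2^{-j}l)\leq8\eps^{-q}\,\Phi(l).\qedhere
\]
\end{proof}

\subsection{From volume to area}

Theorem~\ref{volume} does not see how $\X$ is placed inside $\R$. To take advantage of this, we need only the following properties of the algebras of concentric balls.

\begin{definition}
A causal chain is a family $(\R_a)_{a\in\Rl}$ of von Neumann algebras on $\Hil$ such that
\begin{enumerate}
\item[i)] $\R_a=\Cl1$ for $a\leq0$,
\item[ii)] $\R_a\subset\R_b$ is a split inclusion for $a<b$,
\item[iii)] $\alpha_t(\R_a)\subset\R_{a+|t|}$ for all $a$ and $t$.
\end{enumerate}
We then write $I(a,b)=I(\R_a:\R_b')$ for $a<b$.
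\end{definition}

A subset of $\Rl$ is called $s$-separated if its points have mutual distances at least $s$.

\begin{theorem}\label{main}
Let $(\R_a)$ be a causal chain, and suppose that $\log\nu_\beta(\R_{4R})\leq\Phi(\beta)$ for $0<\beta\leq R$, with $\Phi$ admissible. Then, for $0<s\leq R$ and every $s$-separated set $T\subset(0,R]$,
$$\sum_{a\in T}I(a,a+s)\lesssim\Phi(s).$$
\end{theorem}
\begin{proof}
We first show that the contributions of different collars add up, with errors that involve only wider collars.

\begin{lemma}\label{comb}
Let $0<s\leq L$, and let $a_1<\dots<a_k$ be $6L$-separated. There are type~I factors $\X,\Y$ such that
\begin{equation}\label{where}
\alpha_t(\X)\subset\R_{a_k+s}\cap\R_{a_1-3L}'\cap\Y',\qquad|t|\leq s/3,
\end{equation}
and
\begin{equation}\label{combineq}
\sum_jI(a_j,a_j+s)\leq I(\X:\Y)+\sum_j\big[I(a_j-L,a_j)+2I(a_j+L,a_j+2L)\big].
\end{equation}
\end{lemma}

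To prove the lemma, we choose type~I factors $\N_j^1,\dots,\N_j^4$ with
\begin{align*}
\R_{a_j-2L}&\subset\N_j^1\subset\R_{a_j-L},&\R_{a_j}&\subset\N_j^2\subset\R_{a_j+s/3},\\
\R_{a_j+2s/3}&\subset\N_j^3\subset\R_{a_j+s},&\R_{a_j+2L}&\subset\N_j^4\subset\R_{a_j+3L}.
\end{align*}
These $4k$ factors are nested, so they define a factorization
$$\Hil\cong D_0\otimes(A_1\otimes G_1\otimes C_1\otimes D_1)\otimes\dots\otimes(A_k\otimes G_k\otimes C_k\otimes D_k),$$
in which $\N_j^1,\N_j^2,\N_j^3,\N_j^4$ consist of all operators on the spaces to the left of $A_j,G_j,C_j,D_j$, respectively. Let $\X$ be generated by the $\B(A_j)$, and $\Y$ by the $\B(C_j)$. For $|t|\leq s/3$,
$$\alpha_t(\B(A_j))\subset\R_{a_j+2s/3}\cap\R_{a_j-3L}',\qquad\B(C_i)\subset\R_{a_i+3L}\cap\R_{a_i+2s/3}'.$$
These two algebras commute, both for $i\geq j$ and for $i<j$, and \eqref{where} follows.

For a tensor factor $W$, let $J(W)$ be the mutual information between everything to its left and everything to its right. By monotonicity,
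$$J(G_j)\geq I(a_j,a_j+s),\quad J(A_j)\leq I(a_j-L,a_j),\quad J(C_j)\leq I(a_j+L,a_j+2L).$$
So it suffices to show that, in any pure state,
\begin{equation}\label{fin}
\sum_jJ(G_j)\leq I(A_1\dots A_k:C_1\dots C_k)+\sum_j\big[J(A_j)+2J(C_j)\big].
\end{equation}

Assume first that all the spaces are finite-dimensional. The conditional mutual information $I(X:Y|U)=I(X:YU)-I(X:U)$ is symmetric in $X,Y$ and at most $I(X:YU)$. For a pure state on $XYUV$, it equals $I(X:Y|V)$, because complementary subsystems have the same entropy. Fix $j$ and drop it from the notation. Let $X$ stand for everything to the left of $A$, and $Y$ for everything to the right of $C$. Then
\begin{align*}
J(G)=I(XA:CY)&=I(A:C)+I(A:Y|C)+I(X:CY|A)\\
&=I(A:C)+I(A:Y|XG)+I(X:CY|G)\\
&\leq I(A:C)+J(C)+J(A).
\end{align*}
On the other hand, with $\mathbf C=C_1\dots C_k$ and $A_{<j}=A_1\dots A_{j-1}$, the chain rule and monotonicity give
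\begin{align*}
I(A_1\dots A_k:\mathbf C)&=\sum_j\big[I(A_j:\mathbf CA_{<j})-I(A_j:A_{<j})\big]\\
&\geq\sum_jI(A_j:C_j)-\sum_{j\geq2}J(C_{j-1}).
\end{align*}
Together, these two estimates prove \eqref{fin}.

In infinite dimensions the individual entropies may be infinite, and we truncate (compare \cite{Shi}). On each tensor factor, take non-zero projections $Q_n\uparrow1$ of finite rank. Let $\Pi_n$ be their tensor product, $c_n=\|\Pi_n\Om\|^2\to1$, and let $\omega_n$ be the pure state given by $\Pi_n\Om/\sqrt{c_n}$. Apply to each factor the channel $\rho\mapsto Q_n\rho Q_n+\Tr(\rho(1-Q_n))\,Q_n/\Tr Q_n$. This turns $\omega$ into a state $c_n\omega_n+(1-c_n)\omega_n'$ on the finite-dimensional space $\Pi_n\Hil$. The entropy of such a mixture lies between the mean of the entropies and that mean plus the binary entropy $h_2(c_n)$. Hence every mutual information in \eqref{fin} satisfies
$$I_\omega\geq c_nI_{\omega_n}-h_2(c_n).$$
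By lower semicontinuity, also $I_\omega\leq\liminf_nI_{\omega_n}$. Thus $I_{\omega_n}\to I_\omega$, and \eqref{fin} passes to the limit. This proves Lemma~\ref{comb}.\hfill$\square$

\medskip

We now iterate over scales. Fix an integer $M\geq2$ with $M^{p-1}\geq24$. Let $s_j=M^js$, and let $n$ be the last index with $s_n\leq R$. Put $b_0=R$ and $b_{j+1}=b_j+s_{j+1}$, so that $b_j\leq3R$ for $j\leq n$. Let $\Sigma_j$ be the supremum of $\sum_{a\in T}I(a,a+s_j)$ over all finite $s_j$-separated sets $T\subset(-\infty,b_j]$.

For $j<n$, such a set $T$ is the union of $6M$ sets $T'$ which are $6L$-separated, with $L=s_{j+1}$. We apply Lemma~\ref{comb} to each non-empty $T'$. By \eqref{where}, Theorem~\ref{volume} applies with $\R=\R_{4R}$ and $l=s_j/3$. It gives $I(\X:\Y)\leq C_1\Phi(s_j)$, where $C_1$ depends only on $q$. The points $a\pm L$, $a\in T'$, form an $L$-separated subset of $(-\infty,b_{j+1}]$. So the last sum in \eqref{combineq} is at most $2\Sigma_{j+1}$, and
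$$\Sigma_j\leq6MC_1\Phi(s_j)+12M\,\Sigma_{j+1}.$$

For $j=n$ we have $s_n>R/M$. Then $T$ has at most $3M+1$ positive points, and the other points contribute nothing. For each $a\in T$, we apply Theorem~\ref{volume} to a type~I factor between $\R_a$ and $\R_{a+s_n/3}$ and to $\Y=\R_{a+s_n}'$. This gives $I(a,a+s_n)\leq C_1\Phi(s_n)$, so that $\Sigma_n\leq6MC_1\Phi(s_n)$. Since $\Phi(s_j)\leq M^{-pj}\Phi(s)$, we arrive at
$$\Sigma_0\leq6MC_1\sum_{j=0}^n(12M^{1-p})^j\,\Phi(s)\leq12MC_1\Phi(s).$$
The proof of Theorem~\ref{main} is complete.
\end{proof}

\section{The area law for local nets}\label{S:nets}

Let $O\mapsto\A(O)$ be a net of von Neumann algebras on $\Rl^{1+d}$, $d\geq2$, in its vacuum representation. We make the usual assumptions: isotony, locality, translation covariance with the spectrum condition, and uniqueness and the Reeh--Schlieder property of the vacuum $\Om$. For an open set $X\subset\Rl^d$, we write $\A(X)$ for the algebra of its domain of dependence. This domain consists of all $(t,x)$ for which $X$ contains the closed ball of radius $|t|$ around $x$. We set $\A(\emptyset)=\Cl1$, denote by $B_r$ the open ball of radius $r$ around $0$, and write $I(a,b)=I(\A(B_a):\A(B_b)')$.

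Our hypothesis is that, for some $r_0\geq0$ and some admissible function $f$,
\begin{equation}\label{BW}
\log\nu_\beta(\A(B_r))\leq r^df(\beta),\qquad r\geq r_0,\quad0<\beta\leq r.
\end{equation}
The choice $f(\beta)=c\beta^{-d}$ is \eqref{SB}. Other powers greater than one are allowed, and so are logarithmic factors like the one in the estimate of \cite{BW} for the free field. Note that \eqref{BW} is also used at low temperatures, up to $\beta$ of order $r$.

By \eqref{BW} and \eqref{adm}, $\log\nu_\beta(\A(O))$ grows at most like a power of $1/\beta$ as $\beta\to0$, for every bounded $O$. According to Buchholz, D'Antoni and Fredenhagen \cite{BDF}, this implies that $\A(O_1)\subset\A(O_2)$ is split whenever $O_1,O_2$ are bounded and open with $\overline{O_1}\subset O_2$. Consequently, if $h:\Rl^d\to[0,\infty)$ is $1$-Lipschitz and tends to infinity at infinity, then
\begin{equation}\label{chain}
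\R_a=\A(\{x:h(x)<a\})
\end{equation}
is a causal chain. From now on, implied constants may also depend on $d$.

\begin{theorem}\label{nets}
Assume \eqref{BW}. Let $R\geq r_0$ and $0<s\leq R$, and put $\Gamma=R^{d-1}s\,f(s)$. In the case \eqref{SB}, this is $\Gamma=c\,(R/s)^{d-1}$.
\begin{enumerate}
\item[i)] For every $s$-separated set $T\subset(0,R]$,
$$\frac sR\sum_{r\in T}I(r,r+s)\lesssim\Gamma.$$
For every $\eps>0$, one has $I(r,r+s)\lesssim\Gamma/\eps$ for all $r\in(0,R]$ outside a set of measure at most $\eps R$.
\item[ii)] Let $g:\Rl^{d-1}\to\Rl$ be Lipschitz, and let
$$X\subset B_R\cap\{(x',x_d):x_d<g(x')\},\qquad Y\subset\{(x',x_d):x_d>g(x')+s\}$$
be open. Then $I(\A(X):\A(Y))\lesssim\Gamma$, with a constant that also depends on the Lipschitz constant of $g$.
\item[iii)] If the net is covariant under unitary dilations fixing $\Om$, then $I(R,R+s)\lesssim\Gamma$.
\item[iv)] The bound $I(R,R+s)\lesssim\Gamma$ also holds if
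$$\log\nu_\beta\big(\A(B_b)\cap\A(B_a)'\big)\leq b^{d-1}(b-a)f(\beta)$$
whenever $b\geq r_0$, $0<a<b$ and $0<\beta\leq b-a$.
\end{enumerate}
\end{theorem}
\begin{proof}
{\em i)} The first claim is Theorem~\ref{main} for $h(x)=|x|$ and $\Phi=(4R)^df$. Let $C$ be its implied constant, and let $T$ be a maximal $s$-separated subset of
$$\{r\in(0,R]:I(r,r+s)>2C\Gamma/\eps\}.$$
Then $|T|\leq\eps R/(2s)$, and the displayed set is covered by $|T|$ intervals of length $2s$.

\smallskip
\noindent{\em ii)} Let $\kappa=(1+{\rm Lip}(g)^2)^{1/2}$, and consider the chain \eqref{chain} for
$$h(x)=\max\Big\{0,\;\frac{x_d-g(x')}{\kappa},\;\frac{|x|}{\kappa}-R\Big\}.$$
For every $a>0$, translation by $\kappa a$ in the last coordinate moves $X$ into $\{h<a\}$ and $Y$ into $\{h>a+s/\kappa\}$. By locality and the translation invariance of $\omega$,
$$I(\A(X):\A(Y))\leq I(\R_a:\R_{a+s/\kappa}').$$
We sum over the multiples $a$ of $s/\kappa$ in $(0,R]$, of which there are at least $R/(2s)$. Since $\{h<4R\}\subset B_{5\kappa R}$, Theorem~\ref{main} applies with $\Phi=(5\kappa R)^df$. The claim follows from $f(s/\kappa)\leq\kappa^qf(s)$.

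\smallskip
\noindent{\em iii)} For $a\geq R$, dilation covariance gives
$$I(a,a+s)=I(R,R+sR/a)\geq I(R,R+s).$$
We apply {\em i)}, with $2R$ in place of $R$, to the points $R,R+s,\dots$ of $[R,2R]$. There are at least $R/s$ of them.

\smallskip
\noindent{\em iv)} If $s>R/10$, we use {\em i)} with $T=\{R\}$. Otherwise, let $M$ and $s_j=M^js$ be as in the proof of Theorem~\ref{main}, let $n$ be the last index with $s_n\leq R/10$, and put
$$m_j=\sup\{I(a,a+s_j):|a-R|\leq2s_j\}.$$
For $j<n$, we apply Lemma~\ref{comb} to a single such point $a$, with $L=s_{j+1}$. Then $|a\pm L-R|\leq2L$, $R\leq a+L\leq2R$ and $a-3L>0$. By \eqref{where}, Theorem~\ref{volume} applies with $\R=\A(B_{a+L})\cap\A(B_{a-3L})'$. Hence, with a constant $C$ depending only on $d,p,q$,
$$m_j\leq CR^{d-1}s_jf(s_j)+3m_{j+1}.$$
Since $s_n>R/(10M)$, part {\em i)} gives $m_n\lesssim R^df(s_n)\lesssim R^{d-1}s_nf(s_n)$. Finally, $3^js_jf(s_j)\leq8^{-j}sf(s)$ by \eqref{adm}, and so $m_0\lesssim\Gamma$.
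\end{proof}

For a conformal theory, the hypothesis can be read off from the spectrum of scaling dimensions. Consider a conformally covariant local net on the cylinder $\Rl\times S^d$, with conformal Hamiltonian $D\geq0$. We identify Minkowski space with a part of the cylinder in the usual way. The time-zero cap of angular radius $a$ then corresponds to the ball of radius $\tan(a/2)$.

\begin{proposition}
Suppose that this net has the split property, and that $\log\Tr e^{-\beta D}\leq c\,\beta^{-n}$ for $0<\beta\leq1$, with $n>1$. Then
$$I(r,r+s)\leq C_n\,c\,(r/s)^{n-1},\qquad0<s\leq r,$$
where $C_n$ depends only on $n$.
\end{proposition}
\begin{proof}
Let $\R_a$ be the algebra of the cap of radius $a$ for $0<a<\pi$, and set $\R_a=\Cl1$ for $a\leq0$ and $\R_a=\B(\Hil)$ for $a\geq\pi$. This is a causal chain for $H=D$, and expansion in an eigenbasis of $D$ gives $\nu_\beta(\R_a)\leq\Tr e^{-\beta D}$. Let $\delta=s/(4r)$. For $\frac12\leq a\leq1$,
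$$\log\frac{\tan((a+\delta)/2)}{\tan(a/2)}=\int_a^{a+\delta}\frac{dx}{\sin x}\leq\frac{\delta}{\sin(1/2)}\leq\log\Big(1+\frac sr\Big).$$
By dilation covariance and monotonicity, $I(r,r+s)\leq I(\R_a:\R_{a+\delta}')$. The interval $[\frac12,1]$ contains a $\delta$-separated set of at least $1/(2\delta)$ points. Theorem~\ref{main}, with $R=1$ and $\Phi(\beta)=c\beta^{-n}$, now gives the result.
\end{proof}

\noindent{\bf Remark.} For $n=d$, the coefficient of the area law is thus bounded by a universal multiple of the Stefan--Boltzmann constant $c$. The exponent $d-1$ agrees with the lower bounds of \cite{HS} for scale invariant theories. The restriction $n>1$, which is the condition $p>1$ in \eqref{adm}, excludes conformal theories in one space dimension. There the mutual information diverges logarithmically as the collar shrinks; see \cite{LX} for examples where this is proved.

\begin{thebibliography}{99}

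\bibitem{Ara} H.~Araki, Relative entropy for states of von Neumann algebras II, Publ. RIMS Kyoto Univ. 13 (1977), 173--192.

\bibitem{BKLS} L.~Bombelli, R.~K.~Koul, J.~Lee and R.~D.~Sorkin, Quantum source of entropy for black holes, Phys. Rev. D 34 (1986), 373--383.

\bibitem{BC} F.~G.~S.~L.~Brand\~ao and M.~Cramer, Entanglement area law from specific heat capacity, Phys. Rev. B 92 (2015), 115134.

\bibitem{BDF} D.~Buchholz, C.~D'Antoni and K.~Fredenhagen, The universal structure of local algebras, Commun. Math. Phys. 111 (1987), 123--135.

\bibitem{BW} D.~Buchholz and E.~H.~Wichmann, Causal independence and the energy-level density of states in local quantum field theory, Commun. Math. Phys. 106 (1986), 321--344.

\bibitem{Bur} D.~Bures, An extension of Kakutani's theorem on infinite product measures to the tensor product of semifinite $w^*$-algebras, Trans. Amer. Math. Soc. 135 (1969), 199--212.

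\bibitem{CHMY} H.~Casini, M.~Huerta, R.~C.~Myers and A.~Yale, Mutual information and the F-theorem, JHEP 10 (2015), 003.

\bibitem{CF} F.~Ceyhan and T.~Faulkner, Recovering the QNEC from the ANEC, Commun. Math. Phys. 377 (2020), 999--1045.

\bibitem{Has} M.~B.~Hastings, An area law for one-dimensional quantum systems, J. Stat. Mech. (2007), P08024.

\bibitem{HL} S.~Hollands and R.~Longo, A new proof of the QNEC, Commun. Math. Phys. 406 (2025).

\bibitem{HS} S.~Hollands and K.~Sanders, {\em Entanglement Measures and Their Properties in Quantum Field Theory}, Springer, 2018.

\bibitem{LLQR} G.~Lechner, D.~Li, H.~Queff\'elec and L.~Rodr\'iguez-Piazza, Approximation numbers of weighted composition operators, J. Funct. Anal. 274 (2018), 1928--1958.

\bibitem{LX} R.~Longo and F.~Xu, Relative entropy in CFT, Adv. Math. 337 (2018), 139--170.

\bibitem{Mas} L.~Masanes, Area law for the entropy of low-energy states, Phys. Rev. A 80 (2009), 052104.

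\bibitem{Nar} H.~Narnhofer, Entropy density for relativistic quantum field theory, Rev. Math. Phys. 6 (1994), 1127--1145.

\bibitem{OP} M.~Ohya and D.~Petz, {\em Quantum Entropy and Its Use}, Springer, 1993.

\bibitem{OAI} OpenAI, A two-dimensional area law from a global spectral gap, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{PW} L.~Panebianco and B.~Wegener, Modular nuclearity and entanglement measures, arXiv:2110.05823.

\bibitem{Sak} S.~Sakai, {\em $C^*$-Algebras and $W^*$-Algebras}, Springer, 1971.

\bibitem{Shi} M.~E.~Shirokov, Measures of correlations in infinite-dimensional quantum systems, Sb. Math. 207 (2016), 724--768.

\bibitem{Sre} M.~Srednicki, Entropy and area, Phys. Rev. Lett. 71 (1993), 666--669.

\bibitem{SM} B.~Swingle and J.~McGreevy, Area law for gapless states from local entanglement thermodynamics, Phys. Rev. B 93 (2016), 205120.

\end{thebibliography}

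\end{document}
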